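\documentclass{amsart}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[Lemma]{Definition}
\theoremstyle{remark}\newtheorem{remark}[Lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Holes in the critical self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sites left empty by the self-avoiding walk on $\Z^d$, $d\ge2$, at and just above the critical fugacity $1/\mu$. Duminil-Copin, Kozma and Yadin showed that the supercritical walk is space-filling and asked for a proof that the critical walk is not. We prove that the critical walk in a domain of size $L$ leaves a hole with radius of order at least $L^\varepsilon$ in every macroscopic region, except with probability $\exp(-cL^{d-1/4})$. A similar result holds for the uniform walk.

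We also show that the density of holes of radius $r$ is at least a power of $r$ at the critical point. This bound persists at fugacity $z>1/\mu$ until $r$ reaches a negative power of $z-1/\mu$. Thus, in every dimension, the length scale of the dense phase diverges at the transition.

For the walk crossing a box of almost any aspect ratio, we obtain an empty layer of thickness $L/\log L$, with probability bounded below along a subsequence. The problem as originally posed asks for a hole of size proportional to $L$, and we do not prove that.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The self-avoiding walk is the basic model of a long polymer in a good solvent, and it is a long-standing test case for the mathematical theory of critical phenomena. General accounts are \cite{MS93, BDGS12}. In five or more dimensions the walk is known to be diffusive \cite{HS92}. On $\Z^2$, $\Z^3$ and $\Z^4$ it is difficult even to separate its behavior from the two extremes of a straight line and a space-filling curve.

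The first extreme was excluded in \cite{DH13}, with a quantitative version in \cite{APPP26}. Here we investigate the second. Give a walk across a large domain the weight $z$ for each step, and let $\mu$ be the connective constant. A dense phase appears when $z>1/\mu$ \cite{Mad95b}. Duminil-Copin, Kozma and Yadin \cite{DKY14} proved that the holes in this phase have at most logarithmic size. Their Problem~10 asks for a proof that the walk is not space-filling at $z=1/\mu$. Question~4 of \cite{DH13} raises the same issue for the uniform walk.

Kesten's pattern theorem \cite{Kes63} produces holes of any fixed size, but such holes also occur in the dense phase. To our knowledge it was not known, for $d=2,3,4$, whether the dense phase keeps a bounded length scale all the way down to $z=1/\mu$, as it would at an ordinary first-order transition. We show that it does not.

The proof compares a cost with a gain. We cut the walk into pieces whose ends lie on their own bounding boxes, at a cost in entropy that is only logarithmic for each piece. If the walk fills a region, then a piece there runs close to other pieces along its whole extent. Once it is freed from them, it can send out detours to sites they occupied. The main construction shows that a detour to a \emph{prescribed} site at distance $r$ has weight at least a power of $r$. The gain then exceeds the cost when the pieces are larger than a fixed power of $r$.

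The closest earlier work is that of Duminil-Copin, Ganguly, Hammond and Manolescu \cite{DGHM20}. They insert polygons where two branches of a walk nearly touch, and they recover the insertions from the resulting intersections. We use this idea in Proposition~\ref{P:repulsion}. Their argument concerns planar walks with many Hammersley--Welsh branches, and on $\Z^2$ it applies along a subsequence of scales. We need to treat arbitrary walks at every scale and in every dimension. Our cuts build on the decomposition of \cite{HW62} and the zigzags of \cite{DH13}. Sliding a polygon into contact and then joining it is an idea of Madras \cite{Mad95a}, and filling a hole with a polygon is the method of \cite{DKY14}.

Recent estimates for the numbers of bridges and polygons on $\Z^2$ appear in \cite{Cou26}. For the uniform walk on the honeycomb lattice, the preprint \cite{Ope26} obtains the exact exponents, which is far more than we prove on $\Z^d$. We do not use either work.

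\section{Two self-avoiding walk models}

Fix $d\ge2$. Write $|x|$ for the $\ell^1$ norm, $\dist$ for the associated distance, and $B(y,r)$ for the closed ball in $\Z^d$. A \emph{walk} is a finite self-avoiding nearest-neighbor path, possibly with no steps. A \emph{polygon} is a cycle in the graph $\Z^d$. In both cases $|\omega|$ is the number of edges. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $d$ unless we say otherwise.

\bigskip\noindent
{\bf The uniform walk:} Let $\prob_n$ be the uniform distribution on the $c_n$ walks with $n$ steps that start at $0$. The connective constant is $\mu:=\lim c_n^{1/n}$.

\bigskip\noindent
{\bf The walk in a domain:} Let $\Omega\subset\mathbb R^d$ be a nonempty bounded open set whose boundary has zero volume. For each positive integer $L$, take a set $\Omega_L\subseteq\Z^d\cap L\overline\Omega$ and two sites $a_L,b_L\in\Omega_L$. We assume the following, as holds for the usual discretizations of balls and boxes.
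\begin{itemize}
\item For each compact $U\subset\Omega$, the set $\Omega_L$ contains $\Z^d\cap LU$ when $L$ is large.
\item The points $a_L/L$ and $b_L/L$ converge to points of $\partial\Omega$.
\item Some walk in $\Omega_L$ with $O(L)$ steps joins $a_L$ to $b_L$.
\end{itemize}
Under $\prob_{L,z}$, a walk $\gamma$ from $a_L$ to $b_L$ in $\Omega_L$ has probability proportional to $z^{|\gamma|}$.

\bigskip
We use three classical facts; see Sections 1.2, 3.1 and 3.2 of \cite{MS93}. A \emph{strict bridge} is a walk whose first coordinate is uniquely minimized at its start and is maximized at its end. Let $\beta_n$ count the $n$-step strict bridges from $0$, and let $q_n$ count the $n$-edge polygons up to translation. Then
\begin{equation}\label{eq:classical}
\beta_n\le\mu^n\le c_n,\qquad \sum_n \beta_n\mu^{-n}=\infty,\qquad q_n\le(d-1)\mu^n .
\end{equation}
The \emph{weight} of a family of walks or polygons is the sum of $\mu^{-|\omega|}$ over its members.

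\section{Exposed walks}

A \emph{height function} is one of the $2d$ maps $x\mapsto\pm x_i$. The \emph{width} of a walk is the largest value of $\max h-\min h$ along it, as $h$ ranges over the height functions.

\begin{definition}
The \emph{depth} of a vertex $x$ of a walk $\omega$ is $\min_h(\max_\omega h-h(x))$. A walk is \emph{exposed} if both of its ends have depth $0$. It is a \emph{bridge} if some height function is minimized at its start and maximized at its end.
\end{definition}

Bridges are exposed, and passing to a subwalk cannot increase the depth of a vertex. Let $E(R)$ be the weight of the exposed walks from $0$ of width at most $R$.

\begin{Proposition}\label{P:exposed}
For $R\ge2$ we have $1\le E(R)\le R^C$.
\end{Proposition}

\begin{proof}
The walk with no steps contributes $1$. For the others, fix the bounding box $\Lambda$, the last vertex $y\ne0$, and height functions $h,h'$ that are maximized at $0$ and $y$, respectively. There are at most $R^C$ choices. Let $G$ be the weight of the corresponding walks. Each has fewer than $(R+1)^d$ steps.

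If $h'=-h$, then adding an initial step and applying a lattice symmetry gives a strict bridge. Hence $G\le\mu(R+1)^d$ by \eqref{eq:classical}.

Otherwise, the reflections in $\{h=h(0)+\frac12\}$ and $\{h'=h'(y)+\frac12\}$ generate a group of order $k\in\{2,4\}$, and the $k$ images of $\Lambda$ are disjoint. Choose $k$ of our walks and reflect one into each image. The $k$ edges that join mirror-image ends complete them to a polygon through $0$, and this polygon determines the walks. Thus
\[
(G/\mu)^k\le\sum_{n\le4(R+1)^d}nq_n\mu^{-n}\le R^C .\qedhere
\]
\end{proof}

\section{Statement of results}

\subsection{Filled cubes}
Partition $\Z^d$ into the \emph{$M$-cubes} $Mv+\{0,\dots,M-1\}^d$, $v\in\Z^d$. Given $\varepsilon>0$, say that a walk $\gamma$ \emph{fills} an $M$-cube if every site of the cube is within distance $M^\varepsilon$ of $\gamma$. Let $F_M(\gamma)$ be the number of filled $M$-cubes.

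\begin{Theorem}\label{T:main}
There are $\varepsilon>0$ and $M_0$, depending only on $d$, such that for all $M\ge M_0$ and $n\ge0$,
\[
\sum_{\gamma}\exp\big(M^{d-1/4}F_M(\gamma)\big)\le\mu^n\exp\big(nM^{-3/4}+M^{5/4}\big).
\]
The sum is over the $n$-step walks from any given site.
\end{Theorem}

We keep this value of $\varepsilon$ in the statements below, and we take $M_0\ge16$.

\begin{Corollary}\label{C:uniform}
For $M\ge M_0$ and $n\ge1$,
\[
\prob_n\big\{M^dF_M\ge4nM^{-1/2}\big\}\le\exp\big(-\tfrac12\max\{4nM^{-3/4},\,M^{d-1/4}\}\big).
\]
In particular, if $M^{d+1/2}\ge4n$, then the probability that some $M$-cube is filled is at most $\exp(-\frac12M^{d-1/4})$.
\end{Corollary}

The last assertion applies to cubes whose volume is much smaller than $n$.

\subsection{Holes at and near the critical point}
Define the density of holes of radius $r$ by
\[
\phi(z,r):=\liminf_{L\to\infty}\frac1{\#\Omega_L}\sum_{y\in\Omega_L}\prob_{L,z}\{\dist(y,\gamma)>r\}.
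\]

\begin{Theorem}\label{T:domain}
There are $\alpha$, $r_0$ and $C$, depending only on $d$, for which the following hold.
\begin{itemize}
\item[(a)] For each $\eta>0$ there is $c_\eta>0$ such that, for large $L$,
\[
\prob_{L,1/\mu}\{F_{\lfloor\eta L\rfloor}\ge1\}\le\exp(-c_\eta L^{d-1/4}).
\]
\item[(b)] If $r\ge r_0$ and $0\le\log(\mu z)\le r^{-\alpha}$, then $\phi(z,r)\ge r^{-\alpha}$.
\item[(c)] If $z\ge1/\mu$, $D\ge r_0$ and $B(y,3D)\subseteq\Omega_L\setminus\{a_L,b_L\}$, then
\[
\prob_{L,z}\{\dist(y,\gamma)=D\}\le D^C(\mu z)^{-D}.
\]
\end{itemize}
\end{Theorem}

A natural length scale for the dense phase is the radius at which the polynomial lower bound first fails:
\[
\xi(z):=\inf\{r\ge r_0:\phi(z,r)<r^{-\alpha}\}.
\]

\begin{Corollary}\label{C:length}
We have $\xi(1/\mu)=\infty$, and $\xi(z)\ge(\log\mu z)^{-1/\alpha}$ for $z>1/\mu$. For the planar disc, discretized as in \cite{DKY14}, we also have $\xi(z)\le(\log\mu z)^{-2}$ when $z>1/\mu$ is close enough to $1/\mu$.
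\end{Corollary}

\subsection{Nearly macroscopic holes}
Let $\mathbb Q_{L,m}$ be the law of the walk with fugacity $1/\mu$ from $0$ to $Le_1$ in $[0,L]\times[-m,m]^{d-1}$. Define its distance from the side walls by
\[
H:=m-\max\{|x_i|:x\in\gamma,\ 2\le i\le d\}.
\]

\begin{Theorem}\label{T:box}
For Lebesgue almost every $t>0$,
\[
\limsup_{L\to\infty}\mathbb Q_{L,\lfloor tL\rfloor}\{H\ge L/\log L\}>0 .
\]
If $g_L=o(L/\log L)$, then $\mathbb Q_{L,\lfloor tL\rfloor}\{H\ge g_L\}\to1$ in measure on compact sets of $t>0$.
\end{Theorem}

\begin{remark}
Problem~10 of \cite{DKY14} asks for a fixed open set $U$ such that the probability of avoiding $LU$ does not tend to $0$. Theorem~\ref{T:box} falls short of this by a factor $\log L$, and it allows a null set of exceptional boxes. We also do not prove that the density of the walk tends to $0$ as $z\downarrow1/\mu$.
\end{remark}

\section{Decompositions into exposed pieces}

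Given an integer $R\ge1$, call a walk \emph{large} if its width is at least $R$, and \emph{small} otherwise.

\begin{Lemma}\label{L:cut}
\begin{itemize}
\item[(a)] A walk whose ends have depths $\Delta_1$ and $\Delta_2$ is a concatenation of at most $2(\Delta_1+\Delta_2)+1$ exposed walks.
\item[(b)] A large exposed walk is a concatenation of exposed walks of width less than $2R$, of which some number $k\ge1$ are large and at most $3(k-1)$ are small.
\item[(c)] Any $n$-step walk is a concatenation of at most $4n/R+4R+1$ exposed walks of width less than $2R$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $h_t$ for the value of $h$ at time $t$, and let $n$ be the number of steps.

(a) Suppose that the start has depth $\Delta\ge1$, attained by $h$. Let $t$ be the first time at which $h$ is maximal, and let $s$ minimize $h$ on $[0,t]$. Cut at $s$ and $t$. The middle piece is a bridge of width at least $\Delta$. All new ends have depth $0$, and the original start has depth at most $\Delta-1$ in the first piece. Repeat this operation, and its time reversal at the other end, until both original ends have depth $0$. Each operation adds two pieces.

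(b) We use induction on $n$. There is nothing to do if the width is less than $2R$. Otherwise choose $h$ and $s<t$ such that $h_s$ is minimal, $h_t$ is maximal and $h_t-h_s\ge2R$. Put $\ell:=h_s+R$. Among the pairs $s\le i\le j\le t$ with $h_i\ge\ell\ge h_j$, take one that maximizes $h_i-h_j$. Such pairs exist because the walk visits level $\ell$ during $[s,t]$.

Maximality gives $h\le h_i$ on $[s,j]$ and $h\ge h_j$ on $[i,t]$. Cutting at $s,i,j,t$ therefore gives five exposed pieces. Those on $[s,i]$ and $[j,t]$ are large, so all five have fewer than $n$ steps. Apply the induction hypothesis to the $m\ge2$ large ones. If $k$ large pieces result, the number of small pieces is at most $3(k-m)+5-m\le3(k-1)$.

(c) Carry out the procedure in (a). Suppose that $j$ operations have $\Delta\ge R$. Each of them creates a large bridge that is not cut again, and there are at most $2R$ other operations. We obtain $j'\ge j$ large pieces and at most $j'+4R+1$ small ones. Now apply (b) to the large pieces. If $k$ large pieces result, there are at most $4k+4R+1$ pieces in all, and $k\le n/R$.
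\end{proof}

Call a bridge \emph{full} if the difference between the heights of its ends equals its width.

\begin{Corollary}\label{C:bridges}
For $R\ge2$, the weight $\Phi$ of the full bridges from $0$ with width in $[R,2R)$ is at least $R^{-C}$.
\end{Corollary}

\begin{proof}
Put $E:=E(2R)$. Cut a large exposed walk of width less than $2R$ at a minimum and a maximum of a coordinate that realizes its width. This gives two exposed walks and a full bridge. Such walks from $0$ therefore have weight at most $E^2F'$, where $F'=\Phi$.

In Lemma~\ref{L:cut}(b), add pieces with no steps so that exactly $3k$ pieces are small. The weight of all large exposed walks from $0$ is then at most
\[
\sum_{k\ge1}\binom{4k}{k}(E^2\Phi)^kE^{3k}\le\sum_{k\ge1}(16E^5\Phi)^k .
\]
That weight is infinite by \eqref{eq:classical}, since only finitely many strict bridges from $0$ are small. Hence $\Phi\ge1/(16E^5)$, and Proposition~\ref{P:exposed} applies.
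\end{proof}

\section{Polygons and detours}

\subsection{Joining}

\begin{Lemma}\label{L:join}
There is an even integer $K$ with the following property. Let $P$ be a walk or a polygon, let $Q$ be a polygon, and suppose that $\dist(P,Q)=\dist(p,Q)=K$ for some $p\in P$. If $P$ is a walk, suppose that its ends lie outside $B(p,2K)$.

Then edges inside $B(p,2K)$ can be added and deleted so that $P\cup Q$ becomes a polygon if $P$ is a polygon, and a walk with the same ends as $P$ if $P$ is a walk.
\end{Lemma}

\begin{proof}
Take $J\ge2$ with $2^J>(4J+1)^d$. Put $D:=4dJ$ and $K:=2D$. Place the origin at the midpoint of a shortest path from $p$ to $Q$. Then $|p|=D$, and both $P$ and $Q$ avoid $U:=\{x:|x|<D\}$.

We first open $P$. Choose $k$ with $|p_k|\ge4J$, and let $f$ be the unit vector $-\mathrm{sign}(p_k)e_k$. For $0\le j\le J$ put
\[
X_j:=\{x\in P:|x|=D,\ |x-p|\le2j\}.
\]
Each $x\in X_j$ has two neighbors along $P$. Each such neighbor $u$ satisfies $|u|=D+1$ and $|u+f|=D$. We claim that, for some $j<J$, one of the following occurs:
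\begin{itemize}
\item[(i)] distinct $x,x'\in X_j$ have a common neighbor $u$ along $P$;
\item[(ii)] some $x\in X_j$ has a neighbor $u$ along $P$ with $x':=u+f\notin P$.
\end{itemize}
Otherwise, $u\mapsto u+f$ maps $2\#X_j$ distinct vertices into $X_{j+1}$ for each $j<J$. This gives $2^J\le\#X_J\le(4J+1)^d$, a contradiction.

In case (i), delete $u$. In case (ii), replace the edge $\{x,u\}$ by $\{u,x'\}$. Either way, $P$ acquires two new ends $x,x'$ of norm $D$. The paths $(x,x+f,x+2f)$ and $(x',x'+f,x'+2f)$ are disjoint and end at norm $D-2$. Open $Q$ in the same way, with new ends $y,y'$.

For any site $v$, the sites of $B(0,D-2)\setminus\{v\}$ are connected in $U\setminus\{v\}$. Indeed, a path in $B(0,D-2)$ can be diverted around $v$ through sites adjacent to it, using one unit square at a corner and two at a straight passage. Hence no single vertex separates $\{x,x'\}$ from $\{y,y'\}$ in the graph induced on $U\cup\{x,x',y,y'\}$. By Menger's theorem, two disjoint paths in this graph join the two pairs. Adding them completes the construction. All changes lie in $B(0,D+1)\subseteq B(p,2K)$.
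\end{proof}

We fix a rule for this operation and call it \emph{joining}. The result has $|P|+|Q|+O(1)$ edges and contains every vertex of $P\cup Q$ outside $B(p,2K)$. Given the result and $p$, there are at most $C$ possibilities for the graph $P\cup Q$, and hence for its two components.

Call a family of polygons \emph{ample at scale $R$} if its members lie in $B(0,CR)$ and its weight is at least $R^{-C}$. The following two operations preserve ampleness, with a new constant.
\begin{itemize}
\item Pass to the heaviest class of a partition into at most $R^C$ classes.
\item For each pair $(P,Q)$ from two ample families, translate $Q$ to distance $K$ from $P$ and join them.
\end{itemize}
For the second, note that each result comes from at most $R^C$ pairs, since it suffices to specify $p$, the translation and boundedly many edges. We only ever use a bounded number of these operations.

\subsection{Polygons of prescribed shape}
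The next proof is the standard passage from bridges to polygons \cite[Theorem~3.2.4]{MS93}.

\begin{Lemma}\label{L:polygons}
For $R\ge2$ there are a site $v$ with $v_1\ge R$ and a family, ample at scale $R$, of polygons that contain $0$ and $v$ and lie in $\{0\le x_1\le v_1\}$.
\end{Lemma}

\begin{proof}
Take the bridges of Corollary~\ref{C:bridges} in the direction $e_1$ and prefix a step $e_1$. A subfamily of weight at least $R^{-C}$ consists of strict bridges from $0$ to a common site $u$, with $u_1>R$. Choose a linear functional $\psi\neq0$ with $\psi(u)=0$, and a unit lattice vector $e$ with $\psi(e)>0$.

The periodic continuation of a strict bridge is self-avoiding. Take one period, starting at a maximum of $\psi$, and translate it to start at $0$. This is a walk from $0$ to $u$ in $\{\psi\le0\}$. Starting at a minimum gives one in $\{\psi\ge0\}$. Both maps are at most $R^C$-to-one.

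A walk of the first kind, a walk of the second kind translated by $e$, and the edges $\{0,e\}$ and $\{u,u+e\}$ form a polygon. These polygons form an ample family. Translate each so that a vertex with least first coordinate is at $0$, which is again at most $R^C$-to-one. Finally, partition according to the position of a vertex with greatest first coordinate.
\end{proof}

A \emph{link} of length $\ell$ and thickness $\tau$ is a polygon in $[0,\ell]\times[-\tau,\tau]^{d-1}$ that contains its two \emph{tips} $0$ and $\ell e_1$. We use the same word for its images under lattice isometries.

\begin{Lemma}\label{L:links}
For each $\eta>0$ there is $C_\eta$ such that, for every integer $\ell\ge C_\eta$, the links with tips $0$ and $\ell e_1$ and thickness $\eta\ell$ have weight at least $\ell^{-C_\eta}$.
\end{Lemma}

\begin{proof}
Let $R$ be large. Take $P,Q$ from the family in Lemma~\ref{L:polygons}, and put $\rho:=v_1\in[R,CR]$. Fix an integer $s\in[\rho/2,\rho]$. Translate $Q$ so that its vertex $0$ lies on a vertex of $P$ with first coordinate $s$. Then slide it in the direction $e_2$ until its distance from $P$ is $K$, and join.

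The changes occur in $\{s-3K\le x_1\le\rho+2K\}$. So we obtain an ample family of polygons in $\{0\le x_1\le\rho+s\}$ that contain $0$ and a site $v'$ with $v'_1=\rho+s$. We may assume that $v'$ is the same for all of them.

Take two of these polygons and reflect the second in $\{x_1=\rho+s+K/2\}$. They are now at distance $K$, and joining them gives a link of length $2(\rho+s)+K$.

A link can be lengthened by one. Its far tip has an edge in the end face, and we replace that edge by the other three sides of the unit square beyond the face. We thus have ample families of links of every length in $[3\rho+K+1,\,4\rho+K]$, all with thickness at most $CR$.

Now take $R:=\lfloor\eta'\ell\rfloor$, with $\eta'>0$ so small that this thickness is at most $\eta\ell$ and $40\rho\le\ell$. Write $\ell+K$ as a sum of $N:=\lceil(\ell+K)/(4\rho)\rceil$ integers $m_i$ that differ by at most one. Then $3.5\rho\le m_i\le4\rho$. Place links of lengths $m_i-K$ along the first axis with gaps of length $K$, and join them in turn. The number $N$ is bounded in terms of $\eta$, so the lemma follows.
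\end{proof}

\begin{Lemma}\label{L:arms}
Let $w\in\Z^d$, with $D:=|w|$ sufficiently large. The polygons $Q$ that satisfy $0\in Q\subseteq B(0,0.6D)$ and have two vertices differing by $w$ have weight at least $D^{-C}$.
\end{Lemma}

\begin{proof}
By symmetry, assume that $w_1\ge D/d$. Put $\lambda:=\lfloor D/(100d)\rfloor$ and $\tau:=\lfloor\lambda/10\rfloor$. Set $u^-_i:=-\lfloor w_i/2\rfloor$ if $|w_i|\ge2\lambda$, and $u^-_i:=3\lambda$ otherwise. Put $u^+:=u^-+w$. Then $|u_i^\pm|\ge\lambda$ for all $i$, and $|u^\pm|\le0.55D$.

Consider the broken line made of the segment from $u_1^-e_1$ to $u_1^+e_1$ and two arms. The arms lead from the ends of this segment to $u^-$ and $u^+$ by changing the coordinates $2,\dots,d$ in order. We build a polygon along this line, one segment at a time. At each stage it will contain the two ends of the part of the line used so far, and it will lie within $\ell^\infty$ distance $2\tau$ of that part. All links used have thickness $\tau$ and length in $[\lambda/4,D]$. They come from families that are ample at scale $D$, by Lemma~\ref{L:links}.

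Start with a link along the first segment. Suppose that the current polygon $S$ has reached the point $y$ on the arm to $u^+$, and that the next segment runs from $y$ to $y+me_i$. We may assume $m\ge\lambda$, since the other sign and the other arm are symmetric. On $S\cap\{x_1\ge0\}$ we have $|x_i|\le2\tau$. The rest of $S$ is farther than $K$ from the links we are about to add.

Take a link of length $\ell:=\lfloor m/2\rfloor$ in the direction $e_i$, with its first tip at $y$. Slide it in the direction $e_i$ until its distance from $S$ is $K$. This takes $s\le2\tau+K$ steps. Join it to $S$. The changes have $x_i\le2\tau+2K<\ell$. So the new polygon contains $y+(s+\ell)e_i$, and $x_i\le s+\ell$ on its part in $\{x_1\ge0\}$.

A link with tips $y+(s+\ell+K)e_i$ and $y+me_i$ is therefore at distance exactly $K$ from the new polygon, and its length is at least $\lambda/4$. Join this link too. All changes are within $3K$ of the added links, so the required properties persist.

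We end with an ample family of polygons containing $u^-$ and $u^+$. Each has a vertex $o$ with $o_1=0$, and necessarily $|o|\le2d\tau$. The polygon lies within distance $0.55D+4d\tau\le0.6D$ of $o$. Translating by $-o$ is at most $D^C$-to-one and completes the proof.
\end{proof}

\subsection{A detour through a prescribed site}

\begin{Proposition}\label{P:detour}
There is $D_0$ with the following property. Let $\omega$ be a walk and $y$ a site with $D:=\dist(y,\omega)\ge D_0$, and suppose that the ends of $\omega$ lie outside $B(y,3D)$. Then there is a family $\DD(\omega,y)$ of walks with the same ends as $\omega$ such that:
\begin{itemize}
\item[(a)] each member visits $y$, has at least $|\omega|+D$ steps, and differs from $\omega$ only in edges inside $B(y,2D)$;
\item[(b)] the weight of $\DD(\omega,y)$ is at least $D^{-C}\mu^{-|\omega|}$;
\item[(c)] given $\omega'$, $y$ and $r$, at most $Cr^d$ walks $\omega$ satisfy $\dist(y,\omega)\le r$ and $\omega'\in\DD(\omega,y)$.
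\end{itemize}
\end{Proposition}

\begin{proof}
Let $y+w$ be a vertex of $\omega$ nearest to $y$. Take $Q$ as in Lemma~\ref{L:arms}, with $u,u+w\in Q$. As $q$ moves along $Q$ from $0$ to $u$, the translate $Q_q:=Q+y-q$ always contains $y$ and lies in $B(y,1.2D)$. Its distance from $\omega$ is at least $0.4D$ initially, is $0$ finally, and changes by at most one in each step.

Stop when this distance is $K$, and join $Q_q$ to $\omega$. The point $p\in\omega$ used in the join satisfies $D\le|p-y|\le1.2D+K$. So Lemma~\ref{L:join} applies, and the vertex $y$ survives. Let $\DD(\omega,y)$ be the set of results as $Q$ varies.

Part (a) follows because $|Q|\ge2D$. The result, $p$ and $q$ determine $Q$ up to $C$ choices, which gives (b). The result and $p$ determine $\omega$ up to $C$ choices, which gives (c).
\end{proof}

\section{Filled cubes: Proof of Theorem~\ref{T:main}}

\subsection{Repulsion from an obstacle}
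Fix integers $D_0\le r\le M$. For a walk $\omega$ and a set $O\subseteq\Z^d$, let $\kappa(\omega,O)$ be the largest size of a set of sites $y\in O$ that satisfy $r\le\dist(y,\omega)\le3r$ and have mutual distances greater than $12r$.

\begin{Proposition}\label{P:repulsion}
There is $C_1$, depending only on $d$, such that with $\theta:=r^{-C_1}$ and $\sigma:=C_1r\log M$,
\[
\sum_\omega\mu^{-|\omega|}e^{\theta\kappa(\omega,O)}\le e^\sigma
\]
for every $O$. The sum is over the exposed walks of width at most $M$ that start at a given site and avoid $O$.
\end{Proposition}

\begin{proof}
For each $\omega$, choose a set that realizes $\kappa(\omega,O)$. Discard its points within distance $9r$ of an end of $\omega$. The remaining set $Y_\omega$ has size at least $\kappa(\omega,O)-C$.

Given $S\subseteq Y_\omega$ of size $j$, apply Proposition~\ref{P:detour} at the points of $S$ in lexicographic order. The balls $B(y,6r)$, $y\in S$, are disjoint. So a detour at one point changes neither the other detours nor the distances from the other points to the walk. The total weight of the outcomes, counted with multiplicity, is at least $r^{-Cj}\mu^{-|\omega|}$.

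An outcome $\omega'$ lies within distance $9r$ of $\omega$. Its width is therefore at most $19M$, and its ends have depth at most $9r$. By Lemma~\ref{L:cut}(a) and Proposition~\ref{P:exposed}, all possible outcomes together have weight at most
\[
E(19M)^{36r+1}\le M^{Cr}.
\]

We next count the ways in which a given $\omega'$ can arise for a given $j$. Since $\omega$ avoids $O$, the set $\omega'\cap O$ has at most $j(12r+1)^d$ elements, and it contains $S$. This leaves at most $(e(12r+1)^d)^j$ possibilities for $S$. Given $S$, there are at most $Cr^d$ ways to undo each detour. Consequently, for some $C_2$,
\[
\sum_\omega\mu^{-|\omega|}\binom{\#Y_\omega}{j}\le r^{C_2j}M^{Cr},\qquad j\ge0 .
\]
Multiply by $(2r^{C_2})^{-j}$ and sum over $j$ to obtain
\[
\sum_\omega\mu^{-|\omega|}\big(1+\tfrac12r^{-C_2}\big)^{\#Y_\omega}\le2M^{Cr}.
\]
This gives the claim for large enough $C_1$.
\end{proof}

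Let $\mathcal S_N$ be the set of sequences $(\omega^1,\dots,\omega^N)$ of exposed walks of width at most $M$ whose concatenation $\gamma$ is a walk from a given site. Let $O_i^-$ and $O_i^+$ be the sets of vertices of $\gamma$ strictly before and strictly after $\omega^i$. Put $\kappa^\pm:=\sum_i\kappa(\omega^i,O_i^\pm)$.

Applying Proposition~\ref{P:repulsion} to $\omega^N,\dots,\omega^1$ in turn gives
\[
\sum_{\mathcal S_N}\mu^{-|\gamma|}e^{\theta\kappa^-}\le e^{\sigma N}.
\]
Time reversal and translation give the same bound for $\kappa^+$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sequences}
\sum_{\mathcal S_N}\mu^{-|\gamma|}\exp\big(\tfrac\theta2(\kappa^-+\kappa^+)\big)\le e^{\sigma N}.
\end{equation}

\subsection{Completion of the proof}
Put
\[
r:=\lceil M^\varepsilon\rceil,\qquad R:=\lceil120\,r(\sigma+2)/\theta\rceil .
\]
Since $R\le Cr^{C_1+2}\log M$, we can choose $\varepsilon>0$ so that $r\le R\le M^{1/(5d)}$ for large $M$.

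Let $\gamma$ be an $n$-step walk. Apply Lemma~\ref{L:cut}(c) at scale $\lfloor M/8\rfloor$. This gives at most $N_0:=C(n/M+M)$ exposed \emph{coarse} pieces, each of width less than $M/4$.

The \emph{core} of an $M$-cube is the set of its sites at $\ell^\infty$ distance at least $M/3$ from its complement. If a coarse piece meets the core, then the piece and its $2r$-neighborhood lie in the cube.

Refine by Lemma~\ref{L:cut}(b), at scale $R$, each coarse piece of width at least $R$ that meets the core of a filled cube. Call the large pieces produced by these refinements \emph{active}. Let $N(\gamma)$ be the final number of pieces and $N_1(\gamma)$ the number of active ones. Then
\begin{equation}\label{eq:count}
N(\gamma)\le N_0+4N_1(\gamma).
\end{equation}

We first bound $N(\gamma)$ from below. The core of a filled cube contains at least $c(M/R)^d$ vertices of $\gamma$ with mutual $\ell^\infty$ distances greater than $2R$. To find them, take a vertex within distance $r$ of each point of a grid of spacing $5R$ well inside the core. Every piece that meets this core has width less than $2R$ and stays in the cube. Hence, for large $M$,
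\begin{equation}\label{eq:many}
N(\gamma)\ge c(M/R)^dF_M(\gamma)\ge M^{d-1/4}F_M(\gamma).
\end{equation}

Next, let $\omega^i$ be active. Some coordinate takes at least $R+1$ consecutive values on it. Select at least $R/(15r)$ of these values, spaced $15r$ apart. For each one, start at a vertex of $\omega^i$ with that value, and move parallel to another axis until the distance from $\omega^i$ is $2r$. The site reached is in a filled cube, so some $y\in\gamma$ is within distance $r$ of it.

These vertices $y$ satisfy $r\le\dist(y,\omega^i)\le3r$ and have mutual distances at least $13r$. Each of them lies in $O_i^-$ or $O_i^+$. Summing over the active pieces and using \eqref{eq:count}, we get
\[
\tfrac\theta2(\kappa^-+\kappa^+)\ge\frac{\theta R}{30r}N_1(\gamma)\ge(\sigma+2)\big(N(\gamma)-N_0\big).
\]
It follows from \eqref{eq:sequences} that, for each $N\ge1$,
\[
\sum_{\gamma:\,N(\gamma)=N}\mu^{-n}e^{N}\le e^{(\sigma+2)N_0}e^{-N}.
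\]
Sum over $N$ and use \eqref{eq:many}. Since $(\sigma+2)N_0\le M^{1/4}(n/M+M)$ for large $M$, the theorem follows. \qed

\subsection{Proof of Corollary~\ref{C:uniform}}
Let $T:=\max\{4nM^{-3/4},M^{d-1/4}\}$. On the event in question $F_M\ge1$, and so $M^{d-1/4}F_M\ge T$. Also $nM^{-3/4}+M^{5/4}\le T/2$, because $d\ge2$ and $M\ge16$. Now apply Theorem~\ref{T:main}, Markov's inequality and $c_n\ge\mu^n$. \qed

\section{Walks in a domain: Proof of Theorem~\ref{T:domain}}

Put $V:=\#\Omega_L$, which is asymptotic to $L^d\,\mathrm{vol}(\Omega)$. Suppose that $M\ge M_0$ and $0\le\log(\mu z)\le M^{-1/2}$. The normalizing constant of $\prob_{L,z}$ is at least $e^{-O(L)}$, and every walk in $\Omega_L$ has fewer than $V$ steps. Summing Theorem~\ref{T:main} over $n<V$ gives
\begin{equation}\label{eq:domain}
\E_{L,z}\exp\big(M^{d-1/4}F_M\big)\le\exp\big(2VM^{-1/2}+M^{5/4}+O(L)\big),
\end{equation}
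where the implied constant depends on the domain.

(a) Take $z=1/\mu$ and $M=\lfloor\eta L\rfloor$. The exponent on the right of \eqref{eq:domain} is $O(L^{d-1/2})$, so Markov's inequality gives the result.

(b) Take $M:=\lceil r^{1/\varepsilon}\rceil$ and $\alpha:=2d/\varepsilon$. If $r_0$ is large, the hypothesis implies that \eqref{eq:domain} holds. Keep $M$ fixed and let $L\to\infty$. Markov's inequality gives
\[
\prob_{L,z}\{M^dF_M\ge4VM^{-1/4}\}\to0 .
\]
There are $(1-o(1))V/M^d$ $M$-cubes inside $\Omega_L$. Each one that is not filled contains a site at distance greater than $r$ from $\gamma$. Thus $\phi(z,r)\ge(1-4M^{-1/4})M^{-d}\ge r^{-\alpha}$.

(c) Apply Proposition~\ref{P:detour} to each walk $\gamma$ with $\dist(y,\gamma)=D$. The resulting walks join $a_L$ to $b_L$ in $\Omega_L$. Parts (a) and (b) of that proposition give
\[
\sum_{\gamma'\in\DD(\gamma,y)}z^{|\gamma'|}\ge D^{-C}(\mu z)^Dz^{|\gamma|}.
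\]
Each $\gamma'$ arises from at most $CD^d$ walks $\gamma$. Sum over $\gamma$ and divide by the normalizing constant. \qed

\medskip\noindent
{\bf Proof of Corollary~\ref{C:length}.}
The lower bounds restate part (b). For the disc and $z>1/\mu$, Theorem~1 of \cite{DKY14} gives constants $k(z)$ and $k'(z)$ with the following property. With probability tending to one, every component of the set of sites of $\Omega_L$ at graph distance at least $k(z)$ from $\gamma$ has at most $k'(z)\log L$ elements.

In particular, with probability tending to one, every site is within distance $O(\log L)$ of $\gamma$. Apply part (c) to the sites in $LU$, and let the compact set $U$ increase to $\Omega$. For $r\ge r_0$ this gives
\[
\phi(z,r)\le\sum_{D>r}D^C(\mu z)^{-D}.
\]
At $r=(\log\mu z)^{-2}$ the right side is less than $r^{-\alpha}$ when $z$ is close enough to $1/\mu$. \qed

\section{An example: crossing a box}

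We finish by proving Theorem~\ref{T:box}. Let $Z_m$ be the weight of the walks from $0$ to $Le_1$ in $[0,L]\times[-m,m]^{d-1}$. It is nondecreasing in $m$, and for integers $0\le g\le m$,
\[
\mathbb Q_{L,m}\{H\ge g\}=Z_{m-g}/Z_m .
\]

Fix $0<t_0<t_1$, let constants depend on them, and take $L$ large. The walks counted by $Z_m$ are bridges, so $Z_{\lfloor t_1L\rfloor}\le L^C$ by Proposition~\ref{P:exposed}. A link is the union of two walks between its tips. Lemma~\ref{L:links} therefore gives $Z_m^2\ge L^{-C}$ for $m\ge t_0L/4$.

Let $1\le g\le t_0L/2$. In the sum below, each increment of $\log Z_m$ occurs at most $g$ times. Thus
\[
\int_{t_0}^{t_1}-\log\mathbb Q_{L,\lfloor tL\rfloor}\{H\ge g\}\,dt
\le\frac1L\sum_{m=\lfloor t_0L\rfloor}^{\lfloor t_1L\rfloor}\log\frac{Z_m}{Z_{m-g}}
\le\frac{Cg\log L}{L}.
\]
For $g=\lceil L/\log L\rceil$ the right side is bounded. By Fatou's lemma, the lower limit of the integrand is then finite for almost every $t\in[t_0,t_1]$, which is the first assertion. For $g=o(L/\log L)$ the right side tends to $0$, which gives the second. \qed

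\end{document}
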